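\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\newtheorem{prop}[thm]{PROPOSITION}
\theoremstyle{definition}
\newtheorem{defi}[thm]{DEFINITION}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\E}{\mathcal E}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\G}{\mathcal G}
\newcommand{\Rr}{\mathcal R}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\ddt}{\frac{\rm d}{{\rm d}t}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[2]{\medskip\noindent{\it $\bullet$ Step #1: #2}}

\begin{document}

\title{Stability for the Lane-Emden inequality and the long time behavior of the critical mass Keller-Segel equation\\ in dimension $d\geq 3$}
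\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long time behavior of the critical mass Keller-Segel equation with scale invariant diffusion in $\R^d$, $d\geq 3$, for all bounded initial data, with no assumption of symmetry, smallness or decay. A solution converges to a steady state if and only if its initial datum has a finite moment of order $d$, and higher moments give rates of convergence. Every other solution spreads along the family of steady states, and its radius is given asymptotically by an explicit truncated moment of the datum. The proof rests on stability estimates for the sharp inequality that determines the critical mass.
\end{abstract}

\section{Introduction}

Let $d\geq 3$, let $\omega_d$ be the volume of the unit ball $B_1\subset\R^d$, and set
$$m:=2-\frac2d,\qquad q:=\frac1{m-1}=\frac d{d-2},\qquad K(x):=\frac{|x|^{2-d}}{d(d-2)\omega_d}.$$
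For $f\in L^1\cap L^m$ write $c_f:=K*f$ and $\U[f]:=\int fc_f=\|\nabla c_f\|_2^2$. The word {\em density} refers to a non-negative element of $L^1\cap L^m$. The Lane-Emden inequality, a variant of the Hardy-Littlewood-Sobolev (HLS) inequality, states that
\begin{equation}\label{LE}
\frac12\,\U[\rho]\leq q\left(\frac{\|\rho\|_1}{M_c}\right)^{2/d}\int\rho^m
\end{equation}
for all densities $\rho$. Here $M_c=M_c(d)$ is the largest number for which this is true. Among densities of mass $M_c$, equality holds exactly for
$$V_{\lambda,a}(x):=\lambda^{-d}V\Big(\frac{x-a}\lambda\Big),\qquad \lambda>0,\ a\in\R^d,$$
where $V$ is radial and decreasing, has support $\overline{B_1}$, and solves
\begin{equation}\label{EL}
(q+1)V^{m-1}=\Phi_+,\qquad \Phi:=c_V-\gamma,\qquad \gamma:=\frac{M_c}{d(d-2)\omega_d}.
\end{equation}
See \cite[Section 3]{BCL}, and \cite{LO} for $d=3$. Note that $\Phi=-\gamma(1-|x|^{2-d})$ outside $B_1$.

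\begin{defi}[Free energy, deficit and dissipation]
For a density $\rho\neq0$ let
$$\F[\rho]:=q\int\rho^m-\frac12\,\U[\rho],\qquad \ell[\rho]:=\Big(\int\rho^m\Big)^{-1/(d-2)},\qquad \delta[\rho]:=\ell[\rho]^{d-2}\F[\rho].$$
If $\rho\in L^2$ and $\rho^m\in W^{1,1}_{\rm loc}$, let
$$j[\rho]:=\nabla\rho^m-\rho\nabla c_\rho,\qquad \D[\rho]:=\int_{\{\rho>0\}}\frac{|j[\rho]|^2}{\rho}.$$
Otherwise $\D[\rho]:=\infty$.
\end{defi}

Replacing $\rho$ by $\lambda^{-d}\rho(\cdot/\lambda)$ multiplies $\ell$, $\F$ and $\D$ by $\lambda$, $\lambda^{2-d}$ and $\lambda^{2-2d}$, and leaves the deficit $\delta$ unchanged.

The Wasserstein gradient flow of $\F$ is the {\em Keller-Segel equation}
\begin{equation}\label{KS}
\partial_t\rho=\Delta\rho^m-\dv(\rho\nabla c_\rho).
\end{equation}
The exponent $m$ is the one for which diffusion and attraction scale alike, so that \eqref{KS} is invariant under $\rho\mapsto\lambda^d\rho(\lambda^dt,\lambda x)$. For $d=2$ this choice gives the classical equation, with critical mass $8\pi$ and with the Log-HLS inequality in place of \eqref{LE}. We use the following local theory \cite{BRB}. Each bounded density $\rho_0$ is the initial datum of a unique weak solution $\rho\in C([0,T_*);L^1)$ that is bounded on compact time intervals and has $\rho^m\in L^2_{\rm loc}([0,T_*);H^1)$. The mass is conserved, and $T_*=\infty$ unless $\|\rho(t)\|_\infty$ is unbounded.

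In the plane, a good deal is known about solutions of critical mass. Blanchet, Carlen and Carrillo \cite{BCC} found a basin of attraction for each steady state. Carlen and Figalli \cite{CF} made the convergence quantitative by means of stability estimates for sharp functional inequalities, and Carlen \cite{C} improved their rate. Solutions with finite second moment instead collapse in infinite time \cite{BCM}, at a universal scale recently identified by Buseghin and Collot \cite{BC}.

For $d\geq3$, Blanchet, Carrillo and Lauren\c cot \cite{BCL} showed that $M_c$ is the threshold for global existence, and that the $V_{\lambda,a}$ are steady states. They left the asymptotic behavior at mass $M_c$ open. Using comparison principles for the mass concentration \cite{KY}, Yao \cite{Yao} proved that such solutions stay bounded, and that the radial, compactly supported ones converge to a steady state. As far as we know, no convergence result is available without radial symmetry. Thus we ask:

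\medskip
\noindent{$\bullet$} {\it Which solutions of \eqref{KS} with mass $M_c$ converge to a steady state, and what becomes of the others?}
\medskip

Our main theorem gives a complete answer. Put
$$\mu:=\int|x|^2V,\qquad v:=\frac{M_c}{\omega_d}.$$

\begin{thm}\label{main}
Let $\rho_0$ be any bounded density of mass $M_c$. Then the solution of \eqref{KS} is global and bounded, and the following alternative holds as $t\to\infty$.

\smallskip
\noindent{\rm (i)} If $\int|x|^d\rho_0<\infty$, then $\rho(t)\to V_{\lambda_\infty,\bar x}$ in $L^1$, where $\lambda_\infty\in(0,\infty)$ and $\bar x$ is the center of mass of $\rho_0$. If moreover $\int|x|^p\rho_0<\infty$ for some $p>d$, then
\begin{equation}\label{rate}
\|\rho(t)-V_{\lambda_\infty,\bar x}\|_1=o\big(t^{-\min\{p/d-1,\;p/(2d)\}}\big).
\end{equation}
Conversely, if the left side is $O(t^{-b})$ for some $b>0$, then $\int|x|^p\rho_0<\infty$ for all $0<p<d(1+b)$.

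\smallskip
\noindent{\rm (ii)} If $\int|x|^d\rho_0=\infty$, then $\|\rho(t)-V_{\lambda_*(t),0}\|_1\to0$, where
\begin{equation}\label{law}
\lambda_*(t)^d:=\frac1\mu\int\min\{|x|^d,vt\}\,\rho_0(x)\dd x\ \longrightarrow\ \infty .
\end{equation}
Moreover $\|\rho(t)\|_\infty$ is comparable to $\lambda_*(t)^{-d}$, and so tends to zero.
\end{thm}

\begin{remark}
If $\rho_0$ decays like $|x|^{-d-p}$, then $\lambda_*^d$ is of order $t^{1-p/d}$ for $0<p<d$, and of order $\log t$ for $p=d$. Taking $2<p\leq d$ gives solutions with finite second moment, the setting of \cite{BCL}, that spread forever. Since data with infinite $d$th moment are dense, every steady state is unstable in $L^1((1+|x|^2)\dd x)\cap L^\infty$. The converse statement in (i) shows that the exponent in \eqref{rate} is optimal for $d<p\leq2d$. We do not claim that it is optimal for $p>2d$.
\end{remark}

As in \cite{CF}, we study the flow through stability estimates for the underlying inequality. To state them, fix a function $\phi(x)=\varphi(|x|^2)$, with $\varphi$ smooth, concave and non-decreasing, such that $\phi=|x|^2$ on $B_4$ and $\phi$ is constant outside $B_8$. We shall see that if $\rho$ has mass $M_c$ and $\delta[\rho]$ is small, then there is a unique pair $(\lambda,a)$ for which
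$$\hat\rho(y):=\lambda^d\rho(a+\lambda y)$$
is close to $V$ in $L^1$ and satisfies
\begin{equation}\label{orth}
\int\phi\,\hat\rho=\mu,\qquad\int\nabla\phi\,\hat\rho=0 .
\end{equation}
Write $\Omega_r:=\{|x|>r\}$ and
$$\Rr_L[\rho]:=\int_{\Omega_{2L}}\big(\rho^m+|x|^{2-d}\rho\big).$$
In the next three theorems $\rho$ is a density of mass $M_c$.

\begin{thm}\label{thS}
There are $\delta_0,C>0$, depending only on $d$, such that $\delta[\rho]\leq\delta_0$ implies
$$\|\hat\rho-V\|_1^2+\int_{\Omega_{5/4}}(\hat\rho+\hat\rho^m)\leq C\F[\hat\rho].$$
\end{thm}

\begin{thm}\label{thB}
There is $C$, depending only on $d$, such that $\F[\rho]^2\leq C\,\ell[\rho]^2\,\D[\rho]$.
\end{thm}

\begin{thm}\label{thL}
For all $B,\theta>0$ there are $\delta_1,C>0$, depending only on $d$, $B$ and $\theta$, such that if $\delta[\rho]\leq\delta_1$ and $\|\hat\rho\|_\infty\leq B$, then
\begin{equation}\label{eqL}
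\Big|\F[\hat\rho]-\gamma\int_{\Omega_2}\hat\rho\,\Big|+\Rr_1[\hat\rho]\leq\theta\,\F[\hat\rho]+C\,\D[\hat\rho].
\end{equation}
\end{thm}

A remainder estimate for the Lane-Emden inequality is due to Carlen, Lewin, Lieb and Seiringer \cite{CLLS}, and we claim no novelty for Theorem \ref{thS}. We prove it, by the method of Bianchi and Egnell \cite{BE}, because we need the linear control of the tail and because the proof is used again. The essential new estimate is Theorem \ref{thL}. It says that, up to dissipation, the deficit is a fixed multiple of the mass lying far from the optimizer. All three proofs use compactness, so the constants are not explicit.

Let us explain how \eqref{law} arises. Suppose that $\rho(t)$ consists of a core close to $V_{\lambda,a}$ and a distant tail of small mass $\eta$. The virial identity gives $\mu\ddt\lambda^2\approx2(d-2)\F$, and Theorem \ref{thL} gives $\F\approx\gamma\lambda^{2-d}\eta$. Hence $\mu\ddt\lambda^d\approx v\eta$: the core is slightly subcritical, and it expands while it waits for the missing mass. In the tail the degenerate diffusion is negligible, and particles fall with $\ddt|x|^d=-v$. Therefore $\eta(t)$ is approximately the initial mass of $\{|x|^d>vt\}$, and an integration gives \eqref{law}.

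One must first show that every solution reaches this regime. In the plane the second moment is conserved at critical mass, but here it increases, and the solution might spread at the self-similar rate $t^{1/d}$. We exclude this by combining Theorem \ref{thB} with the free energy in self-similar variables used in \cite{BCL}, which we renormalize so that no moment is needed.

Section \ref{sec2} contains the proofs of Theorems \ref{thS}--\ref{thL}, and Section \ref{sec3} that of Theorem \ref{main}. Constants $C,c>0$ depend only on $d$ unless we say otherwise.

\section{Stability results for the Lane-Emden inequality}\label{sec2}

\subsection{Virial estimates and compactness}

For $\psi$ with bounded second derivatives, define
$$\V_\psi[\rho]:=\int\rho^m\Delta\psi-\frac{d-2}2\iint K(x-y)\frac{(\nabla\psi(x)-\nabla\psi(y))\cdot(x-y)}{|x-y|^2}\rho(x)\rho(y)\dd x\dd y .$$
This vanishes for affine $\psi$, and equals $2(d-2)\F[\rho]$ for $\psi=|x|^2$. If $\rho\in L^2$ and $\nabla\psi$ has compact support, then
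\begin{equation}\label{Vj}
\V_\psi[\rho]=\int\big(\rho^m\Delta\psi+\rho\nabla c_\rho\cdot\nabla\psi\big),
\end{equation}
which is $-\int j[\rho]\cdot\nabla\psi$ when $\D[\rho]<\infty$.

Let $\phi_L:=L^2\phi(\cdot/L)$. This function is non-decreasing in $L$ and equals $|x|^2$ on $B_{4L}$. It satisfies $\Delta\phi_L\leq2d$, $|D^2\phi_L|\leq C$ and $|\nabla\phi_L|\leq2\min\{|x|,8L\}$. If $\rho$ has mass at most $M_c$, then separating $|y|>2L$ from $|y|\leq 2L$ and using \eqref{LE} gives
$$\int_{\Omega_{4L}}\rho\,c_\rho\leq C\Big(\int_{\Omega_{2L}}\rho\Big)^{2/d}\int_{\Omega_{2L}}\rho^m+C\int_{\Omega_{2L}}|x|^{2-d}\rho .$$
It follows that
\begin{equation}\label{vir1}
\big|\V_{\phi_L}[\rho]-2(d-2)\F[\rho]\big|\leq C\Rr_L[\rho],\qquad\big|\V_{\partial_i\phi}[\rho]\big|\leq C\Rr_1[\rho],
\end{equation}
and, because $\Delta\phi_L\leq2d$,
\begin{equation}\label{vir2}
\V_{\phi_L}[\rho]\leq2(d-2)\F[\rho]+C\Big(\int_{\Omega_{2L}}\rho\Big)^{2/d}\Big(\int_{\Omega_{2L}}\rho^m+L^{2-d}\Big).
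\end{equation}

Next, the HLS and H\"older inequalities give
\begin{equation}\label{hls}
\iint\frac{\rho(x)\rho(y)}{|x-y|^{d-1}}\dd x\dd y\leq C\|\rho\|_{2d/(d+1)}^2\leq C\|\rho\|_m^m\|\rho\|_2^{2/d}.
\end{equation}
Since $md/(d-1)=2$, Sobolev's inequality in $W^{1,1}$ then yields, at mass $M_c$,
\begin{equation}\label{w11}
c\|\rho\|_2^m\leq\|\nabla\rho^m\|_1\leq\sqrt{M_c\D[\rho]}+C\|\rho\|_m^m\|\rho\|_2^{2/d}.
\end{equation}
As $2/d<m$, bounds on $\|\rho\|_m$ and $\D[\rho]$ imply bounds on $\|\rho\|_2$ and $\|\rho^m\|_{W^{1,1}}$.

The following lemma is an application of concentration-compactness \cite{Lions}.

\begin{lm}\label{cpt}
Let $\rho_n$ be densities of mass $M_c$ with $\|\rho_n\|_m=\|V\|_m$. If $\F[\rho_n]\to0$, or if $\D[\rho_n]\to0$, then a subsequence of translates of $\rho_n$ converges to $V$ in $L^1\cap L^m$.
\end{lm}

\begin{proof}
Suppose first that $\F[\rho_n]\to0$. The kernel $K$ is the sum of a function in $C_c$, a function that is small in $L^\infty$, and a function that is small in $L^{(d-1)/(d-2)}$. By Young's inequality the last one contributes little to $\U[\rho_n]$. Since $\U[\rho_n]$ stays away from zero, so does $\sup_x\int_{B_1(x)}\rho_n$. After translation, we may assume that $\rho_n\rightharpoonup\rho$ in $L^m$, where $\rho$ has mass $M'>0$.

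Choose $R_n\to\infty$ so that the mass of $\rho_n':=\rho_n1_{B_{R_n}}$ tends to $M'$, and let $\rho_n'':=\rho_n-\rho_n'$. The sequence $\rho_n'$ is tight, so the same splitting of $K$ gives $\U[\rho_n'-\rho]\to0$. Since $\rho_n''\rightharpoonup0$, we get $\F[\rho_n]=\F[\rho_n']+\F[\rho_n'']+o(1)$. By \eqref{LE} both terms are non-negative, so both tend to zero. The mass of $\rho_n''$ stays away from $M_c$, and therefore $\|\rho_n''\|_m\to0$. Also $\F[\rho]\leq0$, so $M'=M_c$ and $\rho$ is an optimizer. Finally $\F[\rho_n']\to\F[\rho]$ forces $\|\rho_n\|_m\to\|\rho\|_m$. The convergence is thus strong, and $\rho$ is a translate of $V$.

Now suppose that $\D[\rho_n]\to0$. By \eqref{w11}, $\rho_n^m$ is bounded in $W^{1,1}$. On each unit cube $Q$,
$$\int_Q\rho_n^m\leq C\Big(\int_Q\rho_n\Big)^{2-m}\|\rho_n^m\|_{W^{1,1}(Q)}^{2-2/m},$$
and the two exponents add up to more than $1$. Summing over a tiling, we see that $\sup_Q\int_Q\rho_n$ stays away from zero. After translation, $\rho_n\to\rho\neq0$ in $L^m_{\rm loc}$ and weakly in $L^2$, and $\nabla c_{\rho_n}\to\nabla c_\rho$ in $L^2_{\rm loc}$. By \eqref{Vj}, $\V_{\phi_L}[\rho]=0$ for all $L$, and then $\F[\rho]=0$ by \eqref{vir1}. Hence $\rho$ is an optimizer of mass $M_c$. No mass is lost, so the convergence holds in $L^1$, and in $L^m$ by the $L^2$ bound.
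\end{proof}

The map
$$(\lambda,a,\rho)\mapsto\int(\phi,\nabla\phi)\Big(\frac{x-a}\lambda\Big)\rho(x)\dd x$$
is $C^1$ on $(0,\infty)\times\R^d\times L^1$. Its derivative in $(\lambda,a)$ at $(1,0,V)$ is diagonal, with entries $-2\mu$ and $-2M_c$. The implicit function theorem and Lemma \ref{cpt} therefore provide the pair $(\lambda,a)$ in \eqref{orth} when $\delta[\rho]$ is small. This pair is a locally Lipschitz function of $\rho\in L^1$, and $\hat\rho\to V$ in $L^1\cap L^m$ as $\delta[\rho]\to0$. In particular, $\lambda$ is comparable to $\ell[\rho]$, and $\F[\hat\rho]$ to $\delta[\rho]$.

\subsection{Proof of Theorem \ref{thS}}

Let $\rho$ have mass $M_c$, and put $h:=\rho-V$. From $\F[V]=0$, $\int h=0$ and \eqref{EL} we obtain
\begin{equation}\label{split}
\F[\rho]=\E[\rho]-\frac12\,\U[h],\qquad\E[\rho]:=\int e,\qquad e:=q\rho^m-\Phi\rho+V^m .
\end{equation}
By Taylor's formula, with $\Phi_-:=\max\{-\Phi,0\}$,
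\begin{equation}\label{elow}
e\geq\frac m2\max\{\rho,V\}^{m-2}h^2+\Phi_-\rho .
\end{equation}
Using the Cauchy-Schwarz inequality in $B_2$, we deduce that if $\E[\rho]\leq1$, then
\begin{equation}\label{Econtrols}
\|h\|_1^2+\int_{\Omega_{5/4}}(\rho+\rho^m)\leq C\E[\rho].
\end{equation}

Let $X:=L^2(B_1,V^{m-2}\dd x)$, which is contained in $L^2(B_1)$, and let $Q(g):=m\int V^{m-2}g^2-\U[g]$. We need the following classical non-degeneracy property.

\begin{lm}\label{nondeg}
If $g\in X\setminus\{0\}$ is orthogonal in $L^2(B_1)$ to $1$, $x_1,\dots,x_d$ and $|x|^2$, then $Q(g)>0$.
\end{lm}

\begin{proof}
Expanding $\F[V+sg]\geq0$ for bounded $g$ with compact support in $B_1$, and arguing by density, we find that $Q\geq0$ on the functions in $X$ with zero integral. Suppose that $Q(g)=0$. Then $g=W(c_g-b)$ for some constant $b$, where $W:=V^{2-m}/m$. Thus $u:=c_g-b$ is a $C^2$ solution of $-\Delta u=Wu$ on $\R^d$.

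Expand $u$ in spherical harmonics. In each degree, the solutions of the radial equation that are regular at the origin form a space of dimension one. Since $\nabla V=W\nabla\Phi$, this space is spanned by $r\Phi'+(d-2)\Phi$ in degree $0$ and by $\Phi'$ in degree $1$. Note that $\Phi'<0$ for $r>0$. If $u_k$ is a coefficient of degree $k\geq2$, then $z:=u_k/\Phi'$ tends to zero at $0$ and at $\infty$, and
$$\big(r^{d-1}\Phi'^2z'\big)'=\big(k(k+d-2)-(d-1)\big)r^{d-3}\Phi'^2z .$$
By the maximum principle, $z=0$. Hence $g$ is a combination of $\dv(xV)$ and the $\partial_iV$. Testing with $|x|^2$ and the $x_i$ gives $g=0$.
\end{proof}

By \eqref{Econtrols}, Theorem \ref{thS} follows if we prove that
\begin{equation}\label{coer}
\E[\hat\rho]\leq C\F[\hat\rho]\qquad\text{when $\delta[\rho]$ is small.}
\end{equation}
Consider densities $\rho_n\neq V$ of mass $M_c$ that satisfy \eqref{orth} and converge to $V$ in $L^1\cap L^m$. It suffices to show that $\F[\rho_n]/\E[\rho_n]$ has a positive limit along a subsequence. Let $s_n^2:=\E[\rho_n]\to0$ and
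$$S_n:=\{x\in B_1:|h_n|\leq\sqrt{s_n}\,V\}.$$
Off $S_n$, \eqref{elow} gives $e_n\geq cs_n^{(2-m)/2}|h_n|^m$. As $m<2$, this implies $\|h_n1_{S_n^c}\|_m=o(s_n)$. Together with \eqref{Econtrols} it also gives $\|h_n1_{S_n^c}\|_1=o(s_n)$. On $S_n$ we have $e_n\geq(\frac m2-o(1))V^{m-2}h_n^2$. Hence, along a subsequence,
$$h_n1_{S_n}/s_n\rightharpoonup g\quad\text{in }X,\qquad\frac m2\int V^{m-2}g^2\leq1 .$$
By \eqref{orth} and $\int h_n=0$, the limit $g$ satisfies the orthogonality conditions of Lemma \ref{nondeg}. Moreover, \eqref{LE} and the compactness of $\U$ on $L^2(B_1)$ give
\begin{equation}\label{Uconv}
\U[h_n/s_n-g]\to0 .
\end{equation}
Therefore $\F[\rho_n]/\E[\rho_n]\to1-\frac12\U[g]$. This limit is $1$ if $g=0$, and it is at least $\frac12Q(g)>0$ otherwise. \qed

\subsection{Proof of Theorem \ref{thB}}

We first show that the internal energy of the tail is of lower order when the dissipation is small.

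\begin{lm}\label{outer}
Let $\rho_n$ have mass $M_c$, and assume that $\rho_n\to V$ in $L^1\cap L^m$ and $\D[\rho_n]\leq\E[\rho_n]$. Then $\int_{\Omega_2}\rho_n^m=o(\E[\rho_n])$.
\end{lm}

\begin{proof}
We drop the index $n$. By \eqref{w11}, $\|\rho\|_2\leq C$. The mass in $B_{5/4}$ creates a bounded field on $\Omega_{3/2}$. Applying \eqref{hls} to $\rho1_{\Omega_{5/4}}$ and using \eqref{Econtrols}, we get
$$\int_{\Omega_{3/2}}|\nabla\rho^m|\leq\Big(\D[\rho]\int_{\Omega_{3/2}}\rho\Big)^{1/2}+C\int_{\Omega_{5/4}}(\rho+\rho^m)\leq C\E .$$
Sobolev's inequality with a cutoff gives $\int_{\Omega_2}\rho^2\leq C\E^{2/m}$. Hence
$$\int_{\Omega_2}\rho^m\leq\Big(\int_{\Omega_2}\rho\Big)^{2-m}\Big(\int_{\Omega_2}\rho^2\Big)^{m-1}\leq C\E^{1+(2-m)(1-1/m)}.\qedhere$$
\end{proof}

If Theorem \ref{thB} fails, then by scaling there are densities with $\|\rho_n\|_m=\|V\|_m$, $\F[\rho_n]>0$ and $\D[\rho_n]=o(\F[\rho_n]^2)$. In particular $\D[\rho_n]\to0$. By Lemma \ref{cpt} we may replace $\rho_n$ by $\hat\rho_n$ and assume that $\rho_n\to V$. Then Lemma \ref{outer}, \eqref{Econtrols} and \eqref{coer} give
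$$\Rr_L[\rho_n]\leq\big(CL^{2-d}+o(1)\big)\F[\rho_n]\qquad\text{for }L\geq1.$$
For $L$ large and fixed, \eqref{vir1} and \eqref{Vj} now imply $\F[\rho_n]\leq\V_{\phi_L}[\rho_n]\leq CL\,\D[\rho_n]^{1/2}$ for large $n$, a contradiction. \qed

\subsection{Proof of Theorem \ref{thL}}

Suppose that the theorem fails for some $B$ and $\theta$. Then there are $\rho_n=\hat\rho_n\leq B$, converging to $V$ in $L^1\cap L^m$, for which the left side of \eqref{eqL} exceeds $\theta\F[\rho_n]+n\D[\rho_n]$. The left side is at most $Cs_n^2$, where $s_n^2=\E[\rho_n]$. Thus
$$\D[\rho_n]=o(s_n^2).$$
In view of \eqref{coer}, we reach a contradiction if we show that the left side is $o(s_n^2)$. Let $g$ be as in the proof of Theorem \ref{thS}. In this proof constants may depend on $B$.

\step{1}{The limit $g$ vanishes.}
By \eqref{elow}, $e_n\geq ch_n^2$, so $h_n/s_n\rightharpoonup g$ in $L^2(\R^d)$. Since $\nabla V^m=V\nabla\Phi$,
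\begin{equation}\label{lin}
\nabla(\rho_n^m-V^m)=j[\rho_n]+\rho_n\nabla c_{h_n}+h_n\nabla\Phi ,
\end{equation}
and $\|j[\rho_n]\|_2=o(s_n)$. Hence $(\rho_n^m-V^m)/s_n$ is bounded in $H^1$. The quotients $(\rho_n^m-V^m)/h_n$ are bounded, converge in measure to $mV^{m-1}$, and are bounded below on compact subsets of $B_1$. By Rellich's theorem, $h_n/s_n\to g$ strongly in $L^2_{\rm loc}(B_1)$.

Dividing \eqref{lin} by $s_n$ and using \eqref{Uconv}, we find
$$\nabla(mV^{m-1}g)=V\nabla c_g+g\nabla\Phi\qquad\text{in }B_1.$$
This says that $mV^{m-2}g-c_g$ is constant in $B_1$. Hence $Q(g)=0$, and $g=0$ by Lemma \ref{nondeg}. With $k_n:=\nabla\rho_n^m-\rho_n\nabla\Phi=j[\rho_n]+\rho_n\nabla c_{h_n}$, we conclude that
\begin{equation}\label{small}
\U[h_n]+\int_{B_{1/2}}h_n^2+\int\frac{|k_n|^2}{\rho_n}=o(s_n^2).
\end{equation}

\step{2}{We carry the smallness across the boundary of the support.}
Drop the index $n$, let $\Pi:=(q+1)\rho^{m-1}$, and define
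$$G:=\int_\Phi^\Pi\Big(\frac{\sigma_+}{q+1}\Big)^q(\sigma-\Phi)\dd\sigma=\frac{(q+1)^2}{q+2}\rho^{2m-1}-\Phi\rho^m+\frac{\Phi V^m}{q+2}.$$
This is a Lipschitz function of $\rho^m$ and $\Phi$, and the chain rule gives
\begin{equation}\label{mult}
\nabla G=(\Pi-\Phi)(\nabla\rho^m-\rho\nabla\Phi)+e\,\nabla\Phi=(\Pi-\Phi)k+e\,\nabla\Phi .
\end{equation}
We have $G\in W^{1,1}(\R^d)$, and both $G$ and $e$ lie between $0$ and $Ch^2$ in $B_{1/2}$. Moreover
$$\rho(\Pi-\Phi)^2\leq Ce .$$
In $B_1$ this follows from \eqref{elow} and $|\Pi-\Phi|\leq(q+1)\max\{\rho,V\}^{m-2}|h|$. Outside $B_1$ it follows from $e=q\rho^m+|\Phi|\rho$.

Let $\xi(x):=\chi(|x|)x/|x|^d$, where $\chi\geq0$ is smooth, vanishes on $[0,1/4]$, and equals $1$ on $[1/2,\infty)$. Then $\xi$ is bounded, and $\dv\xi=0$ outside $B_{1/2}$. Multiplying \eqref{mult} by $\xi$ and using \eqref{small}, we obtain
$$\int e\,|\Phi'|\,|\xi|=\int G\dv\xi+\int(\Pi-\Phi)\,\xi\cdot k\leq C\int_{B_{1/2}}h^2+Cs\Big(\int\frac{|k|^2}\rho\Big)^{1/2}=o(s^2).$$
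As $\Phi'<0$ away from the origin, $\int_{B_R}e=o(s^2)$ for every fixed $R$.

\step{3}{Conclusion.}
For $R>2$ we have $\int_{\Omega_2}|x|^{2-d}\rho\leq C\int_{B_R}e+CR^{2-d}s^2$. Since $R$ is arbitrary, this and Lemma \ref{outer} give $\Rr_1[\rho]=o(s^2)$. Finally, by \eqref{split} and \eqref{small},
$$\F[\rho]=\int_{\Omega_2}\big(q\rho^m+\gamma(1-|x|^{2-d})\rho\big)+o(s^2)=\gamma\int_{\Omega_2}\rho+o(s^2).$$
This is the required contradiction. \qed

\section{Application to the critical mass Keller-Segel equation}\label{sec3}

From now on $\rho(t)$ is a solution of \eqref{KS} with mass $M_c$. We write $\F(t)$, $\ell(t)$, $\delta(t)$ for $\F[\rho(t)]$, $\ell[\rho(t)]$, $\delta[\rho(t)]$.

\subsection{{\it A-priori} estimates}

Let $\psi(t,x)$ be bounded, $C^1$ in $t$ and smooth in $x$, with $\nabla\psi$ of compact support. Then
\begin{equation}\label{weak}
\ddt\int\psi\rho=\int\big(\partial_t\psi+\nabla c_\rho\cdot\nabla\psi+\rho^{m-1}\Delta\psi\big)\rho=\int\rho\,\partial_t\psi+\V_\psi[\rho].
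\end{equation}
Moreover, $\F(t)$ is locally absolutely continuous and
\begin{equation}\label{energy}
\ddt\F(t)=-\D[\rho(t)].
\end{equation}
To check this, note that $\partial_t\rho=\dv j[\rho]$ with $j[\rho]\in L^2_{\rm loc}([0,T_*);L^2)$. Test the equation with $c_\rho$ and with $\int_0^{\rho^m}(\sigma+s)^{-1/m}\dd\sigma$, using the chain rule of \cite{AL}. Then let $s\to0$ by monotone and dominated convergence.

We shall use a regularity lemma of a familiar type. Let $Q_r(t,x):=[t-r^d,t]\times B_r(x)$.

\begin{lm}\label{reg}
For each $k>0$ there is $\eta_k>0$ with the following property. If $r^d\leq t<T_*$ and $\int_{B_r(x)}\rho(t')\leq\eta_k$ for all $t'\in[t-r^d,t]$, then $\rho\leq kr^{-d}$ in $Q_{r/2}(t,x)$.
\end{lm}

\begin{proof}
By scaling we may take $r=1$. Fix $0<k'\leq2^{-d}$. We claim that if the mass bound $\eta$ is small enough, then for every cylinder $Q_s(z)\subset Q_1(t,x)$,
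\begin{equation}\label{dg}
\rho\leq s^{-d}\ \text{ in }Q_s(z)\quad\Longrightarrow\quad\rho\leq k's^{-d}\ \text{ in }Q_{s/2}(z).
\end{equation}
To see this, rescale so that $s=1$. Then $|\nabla c_\rho|\leq C$ in $Q_{3/4}(z)$, and $w:=(\rho-k'/2)_+$ is a weak subsolution of the uniformly parabolic equation
$$\partial_tw=\dv(A\nabla w)-\nabla c_\rho\cdot\nabla w+1,\qquad A:=m\max\{\rho,k'/2\}^{m-1}.$$
The local maximum estimate \cite[Chapter VI]{Lie}, applied on standard parabolic cylinders of small radius $\sigma$, gives $w\leq C_{k'}(\sigma^{-d}\eta+\sigma^2)$ in $Q_{1/2}(z)$. Choosing first $\sigma$ and then $\eta$ proves \eqref{dg}.

Let $S(\varrho)$ be the essential supremum of $\rho$ on $Q_\varrho(t,x)$, and let $\varrho+s\leq1$. Apply \eqref{dg} on the cylinders of radius $\min\{s,S(\varrho+s)^{-1/d}\}$ based at points of $Q_\varrho(t,x)$. This gives $S(\varrho)\leq k'\max\{s^{-d},S(\varrho+s)\}$. Iterate from $\varrho=1/2$ with $s=1/4,1/8,\dots$. Since $S(1)<\infty$, we obtain $S(1/2)\leq4^dk'$.
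\end{proof}

By H\"older's inequality, Lemma \ref{reg} has the following consequence:
\begin{equation}\label{linf}
\ell\geq r\ \text{ on }[t-r^d,t]\quad\Longrightarrow\quad\|\rho(t)\|_\infty\leq Cr^{-d}.
\end{equation}

When $\delta(t)$ is small, let $\lambda(t)$, $a(t)$ and $\hat\rho(t)$ be given by \eqref{orth}, and put
$$\eps:=\F[\hat\rho]=\lambda^{d-2}\F,\qquad\hat\D:=\D[\hat\rho],\qquad\Rr:=\Rr_1[\hat\rho],\qquad\eta:=\int_{\Omega_2}\hat\rho .$$
By Theorem \ref{thS}, $\Rr+\eta\leq C\eps$.

\begin{prop}\label{mod}
There are $\delta_2,B,C_1>0$, depending only on $d$, with the following property. If $\delta(t)\leq\delta_2$ on $[t_1,t_2]$, then on this interval
\begin{gather}
\Big|\ddt\lambda^d-\frac{d(d-2)}\mu\,\eps\Big|+\lambda^{d-1}|\dot a|\leq C\big(\Rr+\eps^{3/2}\big)\leq C\eps,\label{mod1}\\
\Big|\ddt(\lambda^d\eps)+\hat\D\Big|\leq C\eps^2,\label{mod2}
\end{gather}
and $|\ddt\lambda^d|\leq1/4$. If in addition $t\geq t_1+2\lambda(t_1)^d$, then $\|\hat\rho(t)\|_\infty\leq B$, and $\Lambda:=\lambda(1-C_1\eps)^{1/d}$ satisfies
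\begin{equation}\label{mono}
\frac\lambda2\leq\Lambda\leq\lambda,\qquad\ddt\Lambda^d\geq c\,\eps .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{weak} and the implicit function theorem, $\lambda$ and $a$ are $C^1$. Differentiating \eqref{orth} gives
$$\lambda^{d-1}\int(\dot\lambda\,y+\dot a)\cdot\nabla\psi(y)\,\hat\rho(y)\dd y=\V_\psi[\hat\rho],\qquad\psi\in\{\phi,\partial_1\phi,\dots,\partial_d\phi\}.$$
By Theorem \ref{thS}, the matrix of this linear system is ${\rm diag}(2\mu,2M_c,\dots,2M_c)+O(\eps^{1/2})$. Thus \eqref{mod1} follows from \eqref{vir1}, and $|\ddt\lambda^d|\leq1/4$ if $\delta_2$ is small. Since $\lambda^d\eps=\lambda^{2d-2}\F$, we get \eqref{mod2} from \eqref{energy} and \eqref{mod1}.

If $t\geq t_1+2\lambda(t_1)^d$, then $\lambda(t)^d\leq t-t_1$, and $\ell\geq c\lambda(t)$ on $[t-\lambda(t)^d,t]$. So \eqref{linf} gives $\|\hat\rho(t)\|_\infty\leq B$. Now apply Theorem \ref{thL} with this $B$ and a small fixed $\theta$, reducing $\delta_2$ accordingly. Together with \eqref{mod1} it yields $\ddt\lambda^d\geq2c\eps-C_1\hat\D$ for some $c,C_1>0$. Combining this with \eqref{mod2}, and reducing $\delta_2$ once more, we obtain \eqref{mono}.
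\end{proof}

\begin{cl}\label{global}
The solution is global and bounded. For all $t>0$,
\begin{equation}\label{Fdecay}
\ell(t)\geq c\,\ell(0),\qquad\F(t)\leq Ct^{-\alpha},\qquad\text{where }\alpha:=1-\frac2d.
\end{equation}
\end{cl}

\begin{proof}
Scale so that $\ell(0)=1$. Then $\F(t)\leq q$, so $\delta(t)\leq\delta_2$ whenever $\ell(t)\leq\ell_0$, for a suitable $\ell_0=\ell_0(d)<1$. Consider an interval $[t_1,t_2]$ on which $\ell\leq\ell_0=\ell(t_1)$. Up to time $t_1+2\lambda(t_1)^d$ we have $\lambda^d\geq\lambda(t_1)^d/2$, and afterwards $\Lambda$ is non-decreasing. Hence $\ell\geq c$ on $[0,T_*)$. By \eqref{linf} the solution is bounded, and so $T_*=\infty$.

Since $\F\leq q\ell^{2-d}$, Theorem \ref{thB} and \eqref{energy} give $\ddt\F\leq-c\F^{1+1/\alpha}$. This implies the second bound.
\end{proof}

\subsection{Excluding self-similar spreading}

We show first that \eqref{KS} has no self-similar solution of mass $M_c$. Radial symmetry of steady states of equations of this kind was proved in \cite{CHVY} by continuous Steiner symmetrization. Here a short moving plane argument suffices. The use of Jensen's inequality in the radial case follows \cite{CC,CCH}.

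\begin{lm}\label{noexp}
There is no bounded density $\sigma$ of mass $M_c$ such that $\nabla\sigma^m=\sigma\nabla w$, where $w:=c_\sigma-|x|^2/(2d)$.
\end{lm}

\begin{proof}
Suppose that $\sigma$ is such a density. Then $\nabla c_\sigma$ is bounded and uniformly continuous, and $\sigma^m$ is locally Lipschitz. The function $(q+1)\sigma^{m-1}-w$ is locally constant on the open set $\{\sigma>0\}$. Consequently, if $w\geq w(x)$ along a segment starting at $x$, then $\sigma\geq\sigma(x)$ along that segment.

\step{1}{$\sigma$ is radial.}
Fix a unit vector $\nu$. Let $x^s$ be the reflection of $x$ in the plane $\{x\cdot\nu=s\}$, and define
$$\Gamma(s):=\inf_{x\cdot\nu>s}\frac{c_\sigma(x^s)-c_\sigma(x)}{|x^s-x|}.$$
The function $\Gamma$ is bounded and continuous, and
$$w(x^s)-w(x)\geq|x^s-x|\,\big(\Gamma(s)+s/d\big)\qquad\text{for }x\cdot\nu>s.$$
Call $s\geq0$ admissible if $\Gamma(s')+s'/d\geq0$ for all $s'\geq s$. Every large $s$ is admissible.

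If $s$ is admissible, then $w$ is non-increasing in the direction $\nu$ on $\{x\cdot\nu\geq s\}$, and $w(x^s)\geq w(x)$ there. So for $x\cdot\nu>s$ we have $w\geq w(x)$ on the whole segment from $x$ to $x^s$, and therefore $\sigma(x^s)\geq\sigma(x)$. It follows that
$$c_\sigma(x^s)-c_\sigma(x)=\int_{y\cdot\nu>s}\big(K(x-y)-K(x^s-y)\big)\big(\sigma(y^s)-\sigma(y)\big)\dd y\geq0,$$
that is, $\Gamma(s)\geq0$. By continuity, the smallest admissible $s$ cannot be positive. Hence $\sigma(x^0)\geq\sigma(x)$ for $x\cdot\nu>0$. As $\nu$ is arbitrary, $\sigma$ is radial.

\step{2}{The radial case.}
Let $M(r):=\int_{B_r}\sigma$. Then
$$-w'(r)=\frac{M(r)}{d\omega_dr^{d-1}}+\frac rd .$$
So $\sigma$ is decreasing on its support, which is a ball of some radius $r_*$, and $\sigma^m(r)=\int_r^{r_*}\sigma|w'|$. For $r<r_*$, define $T(r)$ by $\int_{B_{T(r)}}V=M(r)$. The map $x\mapsto T(|x|)x/|x|$ has Jacobian $J=\sigma/V(T)$, and the average of $J$ on $B_r$ is $(T/r)^d$. By Fubini's theorem and Jensen's inequality,
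$$\int V^m=\int\sigma^mJ^{1-m}=\int_0^{r_*}\sigma|w'|\Big(\int_{B_r}J^{1-m}\Big)\dd r\geq\omega_d\int_0^{r_*}\sigma|w'|\,r^{2d-2}\,T^{2-d}\dd r .$$
Discarding the term $r/d$ in $|w'|$, and then using Newton's theorem, we get
$$q\int V^m>\frac1{d(d-2)\omega_d}\int_0^{r_*}MM'\,T^{2-d}\dd r=\frac12\,\U[V].$$
This contradicts $\F[V]=0$.
\end{proof}

Now let $\tilde\rho_t(y):=t\rho(t,t^{1/d}y)$, and define
$$f(t):=\F[\tilde\rho_t]=t^\alpha\F(t),\qquad N(t):=2(d-2)\,t^{-2/d}\int_0^t\F(s)\dd s .$$
Both are bounded, by \eqref{Fdecay}. The function $N$ replaces the second moment of $\tilde\rho_t$, which may be infinite.

\begin{lm}\label{tight}
There is $R_0=R_0(d)$ such that for all $R\geq R_0$,
$$\limsup_{t\to\infty}\Big(\int\phi_R\,\tilde\rho_t-N(t)\Big)\leq CR^{-4/d}.$$
\end{lm}

\begin{proof}
Let $L:=Rt^{1/d}$ and $\zeta(s):=\int_{\Omega_L}\rho(s)$. We claim that $\zeta(s)\leq M_c/2$ implies
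$$\int_{\Omega_{2L}}\rho(s)^m\leq C\big(\F(s)+L^{2-d}\big).$$
This is clear unless both $\delta(s)$ and $\ell(s)/L$ are small. If they are, then $\lambda\leq L/3$, and $B_\lambda(a)$ carries more than half of the mass, so that it meets $B_L$. Then $B_{2\lambda}(a)\subset B_{2L}$, and the claim follows from Theorem \ref{thS}.

By \eqref{weak} and \eqref{vir2}, as long as $\zeta(s)\leq M_c/2$,
\begin{equation}\label{boot}
\frac{\rm d}{{\rm d}s}\int\phi_L\rho(s)\leq2(d-2)\F(s)+C\zeta(s)^{2/d}\big(\F(s)+L^{2-d}\big).
\end{equation}
For fixed $R$, dominated convergence gives $\int\phi_L\rho_0=o(t^{2/d})$. So for large $t$, and as long as $s\leq t$ and $\zeta\leq M_c/2$ on $[0,s]$, we have
$$\zeta(s)\leq L^{-2}\int\phi_L\rho(s)\leq CR^{-2}.$$
If $R_0$ is large, this bound holds on all of $[0,t]$ by continuity. Inserting it in \eqref{boot} and integrating proves the lemma.
\end{proof}

\begin{prop}\label{conc}
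As $t\to\infty$, we have $\delta(t)\to0$ and $\lambda(t)+|a(t)|=o(t^{1/d})$. Moreover, for every $\kappa>0$,
\begin{equation}\label{concmass}
\sup_{0\leq t'\leq t}\int_{|x|>\kappa t^{1/d}}\rho(t')\longrightarrow0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\G:=f+N/(2d)$. By \eqref{energy}, for almost every $t$,
\begin{equation}\label{Gdot}
t\,\dot\G=2\alpha f-\D[\tilde\rho_t]-\frac N{d^2}.
\end{equation}

\step{1}{If $t_k\to\infty$ are times at which \eqref{Gdot} holds, and $\liminf t_k\dot\G(t_k)\geq0$, then $\G(t_k)\to0$.}
Write $\sigma_k:=\tilde\rho_{t_k}$. Then
\begin{equation}\label{good}
\D[\sigma_k]+\frac{N(t_k)}{d^2}\leq2\alpha f(t_k)+o(1),
\end{equation}
so $\D[\sigma_k]$ is bounded. It suffices to show that $\ell[\sigma_k]\to0$. Indeed, Theorem \ref{thB} then gives $f(t_k)\to0$, and \eqref{good} gives $N(t_k)\to0$.

Suppose instead that $\ell(t_k)\geq\kappa t_k^{1/d}$ along a subsequence, for some small $\kappa>0$. At any time in $[t_k/2,t_k]$ at which $\ell\leq\kappa t_k^{1/d}$, we have $\delta\leq C\kappa^{d-2}\leq\delta_2$ by \eqref{Fdecay}, and then $|\ddt\lambda^2|\leq Ct_k^{-\alpha}$ by \eqref{mod1}. Hence there is $\kappa'>0$, independent of $k$, such that $\ell\geq\kappa't_k^{1/d}$ on $[(1-\kappa')t_k,t_k]$. By \eqref{linf}, $\sigma_k$ is bounded in $L^\infty$.

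The sequence $\sigma_k$ is tight by Lemma \ref{tight}, and $\sigma_k^m$ is bounded in $W^{1,1}$ by \eqref{w11}. So a subsequence converges in $L^1$ to a bounded density $\sigma$ of mass $M_c$, and we may assume that the terms of \eqref{good} converge. Then $\F[\sigma]=\lim f(t_k)$. Lemma \ref{tight} gives $\int|x|^2\sigma\leq\lim N(t_k)$. The lower semicontinuity of $(\rho,j)\mapsto\int|j|^2/\rho$ gives $\D[\sigma]\leq\lim\D[\sigma_k]$. Letting $L\to\infty$ in \eqref{Vj} and \eqref{vir1}, we also find $\int j[\sigma]\cdot x=-(d-2)\F[\sigma]$. Therefore, by \eqref{good},
$$\int\frac{|j[\sigma]+\sigma x/d|^2}\sigma=\D[\sigma]-2\alpha\F[\sigma]+\frac1{d^2}\int|x|^2\sigma\leq0 .$$
This contradicts Lemma \ref{noexp}.

\step{2}{Conclusion.}
By Step 1, for each $\theta>0$ there is $c_\theta>0$ such that $t\dot\G\leq-c_\theta$ at almost every large $t$ with $\G(t)\geq\theta$. Since $\G\geq0$ and $\int^\infty\dd t/t=\infty$, it follows that $\G\to0$. In particular $N\to0$.

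As $\phi\leq\phi_R$ for $R\geq1$, Lemma \ref{tight} now gives $\int\phi\,\tilde\rho_t\to0$. Thus $\tilde\rho_t$ concentrates at the origin. This proves \eqref{concmass}, because $\rho([0,t_1])$ is compact in $L^1$ for each $t_1$. It also forces $\ell[\tilde\rho_t]\to0$, so that $\delta(t)=\ell[\tilde\rho_t]^{d-2}f(t)\to0$. Finally, the bound on $\lambda$ and $a$ follows from \eqref{concmass} and $\|\hat\rho(t)-V\|_1\to0$.
\end{proof}

\subsection{The fall of the tail}

In the rest of the paper constants may depend on the solution. By Proposition \ref{conc}, there is $t_0\geq1$ such that all the conclusions of Proposition \ref{mod} hold on $[t_0,\infty)$, and $\eps(t)\to0$. By \eqref{mod1} and \eqref{mono}, $|\dot a|\leq C\dot\Lambda$. Hence there is a constant $A$ such that
\begin{equation}\label{core}
B_{2\lambda(t')}(a(t'))\subset B_{A\lambda(t)}\qquad\text{for }t_0\leq t'\leq t .
\end{equation}

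Define the {\em fall time} $\tau$ and the tail distribution $H_t$ by
$$\tau(x):=\frac{|x|^d}v,\qquad H_t(s):=\int_{\{\tau>s\}}\rho(t).$$
Fix $\beta\geq0$, and let
$$I(T):=\int_{t_0}^Tt^\beta\eps(t)\dd t,\qquad P(T):=\int_0^Tt^\beta H_0(t)\dd t .$$
We call a locally integrable function $g\geq0$ {\em negligible} if for every $\theta>0$ there is $C_\theta$ such that
$$\int_{t_0}^Tt^\beta g(t)\dd t\leq\theta\big(I(T)+P(T)\big)+C_\theta\qquad\text{for all }T\geq t_0.$$

\begin{prop}\label{tail}
The functions $\hat\D$ and $\Rr$ are negligible, and for every $\theta>0$ there is $C_\theta$ such that
\begin{equation}\label{IP}
|I(T)-\gamma P(T)|\leq\theta\big(I(T)+P(T)\big)+C_\theta\qquad\text{for all }T\geq t_0 .
\end{equation}
\end{prop}

\begin{proof}
The proof has four steps.

\step{1}{The core.}
By \eqref{mod2}, and since $\eps\to0$ and $\lambda^d=o(t)$,
$$t^\beta\hat\D=-\ddt\big(t^\beta\lambda^d\eps\big)+o(t^\beta\eps).$$
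So $\hat\D$ is negligible. Theorem \ref{thL} applies for every $\theta$ once $t$ is large. Therefore $\Rr$ and $|\eps-\gamma\eta|$ are negligible.

\step{2}{The region where $\tau$ is comparable to $t$, or larger.}
Fix $\kappa\in(0,1/2]$. We claim that as $s\to\infty$, uniformly for $0<t\leq s$ and $\kappa s\leq\tau(x)\leq2s$,
\begin{equation}\label{far}
|\nabla\tau\cdot\nabla c_\rho+1|+|x|^{d-2}\rho^{m-1}=o(1)\,(s/t)^{1-1/d}.
\end{equation}
Indeed, by \eqref{concmass}, at all times up to $s$ all but $o(1)$ of the mass lies within distance $o(s^{1/d})$ of the origin. Lemma \ref{reg}, with $r$ a small multiple of $t^{1/d}$, gives $\rho(t,\cdot)=o(1/t)$ on $B_{|x|/2}(x)$. A density $u$ satisfies $|\nabla c_u|\leq C\|u\|_1^{1/d}\|u\|_\infty^{1-1/d}$, so the mass in this ball creates a field $o(t^{1/d-1})$. The remaining mass creates at $x$ the field $-\frac vd\,x|x|^{-d}+o(|x|^{1-d})$. Since $\nabla\tau=\frac dv|x|^{d-2}x$, the claim follows.

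Let $Z(s):=\sup_{t\leq s}H_t(s)$. For $t\leq\kappa s$ we have $H_t(\kappa s)\leq Z(\kappa s)$. For $\kappa s\leq t\leq s$ and $s$ large, we have $H_t(\kappa s)\leq\eta(t)\leq C\eps(t)$. Hence
\begin{equation}\label{err}
\frac1s\int_0^s\Big(\frac st\Big)^{1-1/d}H_t(\kappa s)\dd t\leq C_\kappa E_\kappa(s),\qquad E_\kappa(s):=Z(\kappa s)+\frac1s\int_{\kappa s}^s\eps(t)\dd t .
\end{equation}

Use \eqref{weak} with $\psi=\chi(\tau/s)$, where $\chi$ is non-decreasing, vanishes on $[0,1/2]$ and equals $1$ on $[1,\infty)$. Here $|\Delta\psi|\leq C|x|^{d-2}/s$, and the main part of the drift term is $-\chi'/s\leq0$. So \eqref{far} and \eqref{err} give
$$Z(s)\leq H_0(s/2)+o(1)E_{1/2}(s).$$
Multiply by $s^\beta$, integrate, and absorb the term containing $Z(s/2)$ into the left side. This gives $\int_{t_0}^Ts^\beta Z\dd s\leq C(I(T)+P(T)+1)$. Consequently $o(1)E_\kappa$ is negligible for each $\kappa$.

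Next use \eqref{weak} on $0\leq t\leq s$ with $\psi=\chi((\tau+t)/s)$, where now $\chi$ increases from $0$ to $1$ on $[1+\kappa,1+2\kappa]$. The derivatives of $\psi$ are supported where $\kappa s\leq\tau\leq2s$, and the main part of the drift term cancels $\partial_t\psi$. Thus $\int\psi\rho$ changes by at most $o(1)E_\kappa(s)$ between $t=0$ and $t=s$. Since $H_s(\kappa s)\leq\eta(s)$ for large $s$, we obtain
\begin{equation}\label{twosided}
H_s(2\kappa s)\leq H_0(s)+o(1)E_\kappa(s),\qquad H_0\big((1+2\kappa)s\big)\leq\eta(s)+o(1)E_\kappa(s).
\end{equation}

\step{3}{The intermediate region.}
Let $\kappa$ be small and $t$ large, and consider $x$ with $|x|\geq2A\lambda(t)$ and $\tau(x)\leq4\kappa t$. By \eqref{core}, the mass in $\Omega_{A\lambda(t)}$ is $o(1)$ at all times in $[t/2,t]$. Lemma \ref{reg} with $r=|x|/8$ gives $\rho(t,\cdot)=o(|x|^{-d})$ on $B_{|x|/4}(x)$. So the mass in $\Omega_{A\lambda}$ creates a field $o(|x|^{1-d})$ at $x$. The rest of the mass lies in $B_{|x|/2}$. Therefore
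\begin{equation}\label{mid}
\nabla\tau\cdot\nabla c_\rho\leq-c_1,\qquad|\nabla\tau|\,|\nabla c_\rho|\leq C,\qquad|x|^{d-2}\rho^{m-1}=o(1),
\end{equation}
where $c_1>0$ depends only on $d$.

Let $\zeta$ be a smooth cutoff that vanishes on $B_2$ and equals $1$ outside $B_3$. Let $\chi$ be smooth, concave and non-decreasing, with $\chi(z)=z$ for $z\leq2$ and $\chi$ constant for $z\geq4$. Define
$$Y(t):=\int\psi\rho(t),\qquad\psi(t,x):=\zeta\Big(\frac x{A\lambda(t)}\Big)\,\kappa t\,\chi\Big(\frac{\tau(x)}{\kappa t}\Big).$$
Then $0\leq Y\leq4\kappa t\eta$.

We estimate the right side of \eqref{weak}. In $B_{3A\lambda}$, the function $\psi$ vanishes on $B_{2\lambda}(a)$, and the factor multiplying $\rho$ is bounded, by \eqref{mid} and $|\ddt\lambda^d|\leq1/4$. The mass in $B_{3A\lambda}\setminus B_{2\lambda}(a)$ is at most $C\Rr$. Outside $B_{3A\lambda}$ we have
$$\partial_t\psi\leq4\kappa,\qquad\nabla c_\rho\cdot\nabla\psi\leq-c_11_{\{\tau\leq2\kappa t\}},\qquad\rho^{m-1}|\Delta\psi|=o(1).$$
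Hence, for large $t$,
$$\dot Y\leq-c_1\big(\eta-H_t(2\kappa t)\big)+5\kappa\eta+C\Rr .$$
Multiply by $t^\beta$ and integrate by parts, using the two bounds on $Y$. We find
\begin{equation}\label{midint}
\Big(1-\frac{(5+4\beta)\kappa}{c_1}\Big)\int_{t_0}^Tt^\beta\eta\dd t\leq\int_{t_0}^Tt^\beta\big(H_t(2\kappa t)+C\Rr\big)\dd t+C_\kappa .
\end{equation}

\step{4}{Conclusion.}
Up to the integral of a negligible function, the right side of \eqref{midint} is at most $P(T)$, by the first inequality in \eqref{twosided}. By the second, and up to an error of the same kind,
$$\int_{t_0}^Tt^\beta\eta\dd t\geq\int_0^Tt^\beta H_0\big((1+2\kappa)t\big)\dd t\geq(1+2\kappa)^{-\beta-1}P(T).$$
Since $\kappa$ is arbitrarily small and $|\eps-\gamma\eta|$ is negligible, \eqref{IP} follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Global existence and boundedness are contained in Corollary \ref{global}. By Theorem \ref{thS} and Proposition \ref{conc},
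\begin{equation}\label{close}
\|\rho(t)-V_{\lambda(t),a(t)}\|_1\leq C\eps(t)^{1/2}\to0 .
\end{equation}
Since $P(\infty)=\frac1{\beta+1}\int\tau^{\beta+1}\rho_0$, Proposition \ref{tail} shows that for every $\beta\geq0$,
\begin{equation}\label{iff}
\int_{t_0}^\infty t^\beta\eps(t)\dd t<\infty\quad\Longleftrightarrow\quad\int|x|^{d(1+\beta)}\rho_0<\infty .
\end{equation}

\step{1}{Finite $d$th moment.}
Here $\eps$ is integrable. By \eqref{mod1} and the lower bound on $\lambda$, the pair $(\lambda,a)$ has a limit $(\lambda_\infty,a_\infty)$ with $\lambda_\infty\in(0,\infty)$. Moreover $\eps$ is comparable to $\F$, and
$$|\lambda(t)-\lambda_\infty|+|a(t)-a_\infty|\leq C\int_t^\infty\F .$$
Since $V$ is Lipschitz with compact support, $V_\infty:=V_{\lambda_\infty,a_\infty}$ satisfies
\begin{equation}\label{upper}
\|\rho(t)-V_\infty\|_1\leq C\F(t)^{1/2}+C\int_t^\infty\F .
\end{equation}
Use \eqref{weak} with $\partial_i\phi_L$ and with $\phi_L$, and let $L\to\infty$. This shows that the center of mass is conserved, and that
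$$\int|x|^2\rho(t)=\int|x|^2\rho_0+2(d-2)\int_0^t\F ,$$
which is bounded. Hence $a_\infty=\bar x$.

If $\int|x|^p\rho_0<\infty$ with $p>d$, apply \eqref{iff} with $\beta=p/d-1$. Since $\F$ is non-increasing, we get $\F(t)=o(t^{-p/d})$. Then \eqref{upper} gives \eqref{rate}.

For the converse, integrate \eqref{mono} to obtain
$$\int_t^\infty\eps\leq C|\lambda_\infty-\lambda(t)|+C\F(t)\leq C\|\rho(t)-V_\infty\|_1$$
for large $t$. The last inequality holds because $\lambda$ is locally Lipschitz on $L^1$, while $\F$ vanishes at $V_\infty$ and is Lipschitz in $L^1$ on uniformly bounded densities of mass $M_c$. If the right side is $O(t^{-b})$, then $t^\beta\eps$ is integrable for all $0\leq\beta<b$, and \eqref{iff} gives the stated moments.

\step{2}{Infinite $d$th moment.}
Take $\beta=0$. Then $vP(T)=\int\min\{|x|^d,vT\}\rho_0\to\infty$, and \eqref{IP} gives $I(T)\sim\gamma P(T)$. Since $\Rr+\eps^{3/2}$ is negligible and $d(d-2)\gamma=v$, integrating \eqref{mod1} yields
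$$\lambda(T)^d\sim\frac{d(d-2)}\mu I(T)\sim\frac v\mu P(T)=\lambda_*(T)^d,\qquad\int_{t_0}^T\lambda^{d-1}|\dot a|\dd t=o\big(\lambda(T)^d\big).$$

It remains to locate the center. Given $\theta\in(0,1)$ and a large $T$, choose $T'<T$ with $\Lambda(T')=\theta\Lambda(T)$. By \eqref{core}, $|a(T')|\leq2A\theta\lambda(T)$. On $[T',T]$ we have $\lambda\geq\theta\lambda(T)/2$, so $|a(T)-a(T')|=o(\lambda(T))$. As $\theta$ is arbitrary, $|a(T)|=o(\lambda(T))$. Together with \eqref{close}, this gives $\|\rho(t)-V_{\lambda_*(t),0}\|_1\to0$.

Finally, $\|\hat\rho(t)\|_\infty\leq B$ and $\hat\rho(t)\to V$ in $L^1$. Hence $\|\rho(t)\|_\infty$ is comparable to $\lambda_*(t)^{-d}$. \qed

\end{document}
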